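\documentclass[reqno,11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Rat}{\mathrm{Rat}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Gal}{Gal}

\title{Density of Hyperbolicity over Non-Archimedean Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
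\maketitle
\tableofcontents

\begin{abstract}
For each $d$, hyperbolic polynomials are dense among the polynomials of degree $d$ over $\QQ_p$ for all but finitely many $p$. For each $p$, density fails in all but finitely many degrees. For rational functions over $\QQ_p$ it fails in every degree $d\geq5$.
\end{abstract}

\section{Introduction}

A real polynomial can be approximated by real polynomials of the same degree that are hyperbolic on the real line. This was proved by Graczyk and \'Swi\k{a}tek \cite{GS} and by Lyubich \cite{Lyubich} in degree~2. Kozlovski, Shen, and van Strien \cite{KSS} proved it in general, settling the real part of Smale's eleventh problem \cite{Smale}. We study the same question over the non-Archimedean local fields.

Let $K$ be such a field, with residue field of cardinality $q$ and characteristic $p$. Write $\Poly_d(K)$ and $\Rat_d(K)$ for the spaces of polynomials and rational functions of degree $d\geq2$ over $K$. Benedetto \cite{BenHyp} introduced hyperbolic maps over $p$-adic fields by means of an expansion condition, and he characterized them as the maps with no critical point in the Julia set. We take this characterization as the definition of \textbf{hyperbolic}. It concerns all critical points, whether or not they lie in $K$.

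Earlier approximation results for non-Archimedean polynomials work over an algebraically closed field. Kiwi \cite{Kiwi} described the space of cubic polynomials over the completed field of Puiseux series. Kiwi and Nie \cite{KN} showed that a tame polynomial whose Berkovich Julia set consists of classical points is a limit of polynomials all of whose critical points escape. Over a local field, Rivera-Letelier \cite{RL} perturbed maps with a preperiodic critical point in order to create recurrence. In particular, for every $p$ he found cubic polynomials over $\QQ_p$ with a recurrent critical point in the Julia set. Our first result removes all critical points from the Julia set, with no restriction on their recurrence and without enlarging the field.

\begin{thmA}[Density]
For every $d\geq2$ there is an integer $N(d)$ with the following property. Let $K$ be a non-Archimedean local field with $p>d$, and suppose that $q\geq N(d)$ or that $d\leq4$. Then the hyperbolic polynomials contain a dense open subset of $\Poly_d(K)$.
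\end{thmA}

The proof has two ingredients. The first is a closing lemma over $K$ (Theorem~\ref{Thm: Closing}). It allows us to redirect a critical value $v$ onto the orbit of a nearby point of the field $K(v)$. For this to help, some nearby point must have a useful orbit. That is not automatic, because the Julia set can contain an open subset of a local field. The second ingredient shows that for large $q$, every such open set contains an iterated preimage of a critical point.

\begin{thmB}[Interior Points]
Suppose that $p>d$ and $q\geq N(d)$, and let $f\in\Poly_d(K)$. Every nonempty open subset of $K$ contains a point whose orbit tends to infinity, or enters a disk that is mapped into itself by an iterate of $f$, or contains a critical point.
\end{thmB}

Some restriction on the degree is unavoidable in Theorem~A, in contrast with the real case. For rational functions, a large residue field does not help.

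\begin{thmC}[Persistent Critical Points]
Let $K$ be a non-Archimedean local field of characteristic different from~$2$, for example any finite extension of any $\QQ_p$. Each of the following spaces contains a nonempty open set of maps having a $K$-rational critical point in the Julia set:
\begin{enumerate}
\item $\Poly_d(K)$ for every $d\geq q+2$, and
\item $\Rat_d(K)$ for every $d\geq5$.
\end{enumerate}
\end{thmC}

The constant $N(d)$ that we obtain is computable but very large, and we do not determine the exact degree at which density first fails for a given field. We also make no claim about the corresponding problem for rational functions over $\CC_p$.

Section~\ref{Sec: Conventions} collects the facts about disks that we need. Section~\ref{Sec: Closing} contains the closing lemma. In Section~\ref{Sec: Interior} we prove Theorem~B and a variant for small degrees, and in Section~\ref{Sec: Density} we deduce Theorem~A. Section~\ref{Sec: Persistent} proves Theorem~C and is independent of Sections~\ref{Sec: Closing}--\ref{Sec: Density}.

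\section{Notation and Conventions}
\label{Sec: Conventions}

\subsection{Fields and Disks}

Write $\OO_K$ for the valuation ring of $K$, $\pi$ for a uniformizer, and $k$ for the completion of an algebraic closure of $K$. The \textbf{Fatou set} of a rational function consists of the points of $\PP^1(k)$ near which its iterates are equicontinuous for the chordal metric. The \textbf{Julia set} is its complement.

Unless it is called open, a \textbf{disk} is a set $D(z,r)=\{x\in k:|x-z|\leq r\}$ with $r>0$. Its diameter is $r$. For a finite extension $E/K$, an \textbf{$E$-disk} is a disk with a center in $E$ and radius in $|E^\times|$. We use the basic theory of power series on disks, for which see \cite[Ch.~3]{BenBook}.

\subsection{Polynomials}

Until the end of Section~\ref{Sec: Density} we assume that $p>d$. Fix $f\in\Poly_d(K)$ with leading coefficient $a$, and let $C\subset k$ be the set of roots of $f'$. Products over $C$ and counts of critical points are taken with multiplicity.

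\begin{lem}
\label{Lem: Disks}
The image of a disk under $f$ is a disk, and
\begin{equation}
\label{Eq: Diameter}
\diam f(D(z,r))=|a|\,r\prod_{c\in C}\max\{r,|z-c|\}.
\end{equation}
The degree of $f$ on a disk exceeds the number of critical points in it by one. On an open or closed disk $U$ with no critical point, $f$ multiplies all distances by the same constant. If such a disk $U$ meets $K$, then $f(U\cap K)=f(U)\cap K$.
\end{lem}

\begin{proof}
Write $f(z+x)=\sum f_jx^j$. The image of $D(z,r)$ has radius $\max_{j\geq1}|f_j|r^j$. Since $|j|=1$ for $1\leq j\leq d$, the polynomials $f(z+x)-f(z)$ and $xf'(z+x)$ have the same Newton polygon. This gives all but the last assertion. That one holds because the inverse of $f|_U$ is a power series over $K$.
\end{proof}

The count of critical points is the case without poles of a formula of Faber \cite[\S3.3]{Faber}. It follows from \eqref{Eq: Diameter} that for disks $B\subset B'$,
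\begin{equation}
\label{Eq: Ratio}
\frac{\diam B'}{\diam B}\leq\frac{\diam f(B')}{\diam f(B)}\leq\left(\frac{\diam B'}{\diam B}\right)^d.
\end{equation}
Equality holds on the left if every critical point is at distance at least $\diam B'$ from a center of $B$.

\subsection{Trapped Points}

Fix $R\geq1$ so large that for $|z|\geq R$ the leading term of $f$ strictly dominates the others, $|f(z)|\geq2|z|$, and $|f'(z)|\geq2$. A point \textbf{escapes} if its orbit leaves $D(0,R)$. The remaining points form the \textbf{filled Julia set} $\KK$. Let $\Per$ be the union of all disks $B$ with $f^m(B)\subset B$ for some $m\geq1$, and put
\[
\TT=\Per\cup\{z\in k:|z|>R\}.
\]
A point is \textbf{trapped} if its orbit meets $\TT$. Trapped points lie in the Fatou set. The first part of the next lemma is a special case of Benedetto's theorem on wandering domains \cite{BenNWD}, and we include his argument.

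\begin{lem}
\label{Lem: Trap}
\begin{enumerate}
\item The set $\Per$ is a finite union of disks permuted by $f$. Every disk contained in $\KK$ is mapped into $\Per$ by an iterate of $f$.
\item Let $E/K$ be finite and let $r>0$. There is $r_1\in(0,r]$ with the following property. Suppose that $B$ is a disk of diameter at least $r$ meeting $E\cap D(0,R)$, and that $B'\not\subset\Per$ is a disk containing $f^n(B)$ for some $n\geq0$. Then $\diam B'\geq r_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The right side of \eqref{Eq: Diameter} is continuous in $r$. Hence every disk in $\KK$ lies in a maximal one, and $f$ maps maximal disks onto maximal disks. Let $D(z_n,r_n)$ be the orbit of a maximal disk. We may assume that $C$ and the orbit $(z_n)$ lie in one finite extension $E'$ of $K$.

Suppose that these disks contain no critical point for $n\geq n_0$. Then $r_{n+1}=|f'(z_n)|r_n$ for such $n$. The ratios $|z_n-c|/r_n$ exceed~$1$ and lie in the discrete set $r_{n_0}^{-1}|E'^\times|$, so they all exceed some $t>1$. The disks $D(z_n,tr_n)$ with $n\geq n_0$ then form a bounded orbit, which contradicts maximality. Thus the orbit meets $C$ infinitely often. Distinct maximal disks are disjoint, so the orbit is eventually periodic and its cycle meets $C$. As $\Per$ is the union of the periodic maximal disks, the first assertion follows.

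For the second, it is enough to treat each of the finitely many disks $B$ of radius $r$ that meet $E\cap D(0,R)$. If $B$ contains an escaping point, then $\diam f^n(B)\to\infty$. Otherwise $f^n(B)\subset\Per$ for all large $n$, and then $B'$ contains one of the finitely many maximal disks of $\Per$.
\end{proof}

If $g\in\Poly_d(K)$ is close to $f$, then $g(B)\subset f(B)$ for each maximal disk $B$ of $\Per$, and $|g(z)|=|f(z)|$ for $|z|>R$. So every point of $\TT$ is trapped for $g$. Consequently, the condition that $z$ be trapped for $g$ is open in the pair $(g,z)$.

\subsection{The Green Function}

For a disk $B$ that meets $\KK$, define
\[
G(B)=\lim_{n\to\infty}d^{-n}\log\max\{1,\sup\nolimits_B|f^n|\}.
\]
Then $G(f(B))=d\,G(B)$, and $G(B)>0$ precisely when $B$ contains an escaping point. Since $f$ is Lipschitz on $D(0,R)$, we have $G(B)\to0$ uniformly as $\diam B\to0$. For $z\in\KK$, the function $G(D(z,r))$ is nondecreasing, unbounded, and convex in $\log r$. It is therefore continuous, and it is strictly increasing wherever it is positive.

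\section{The Closing Lemma}
\label{Sec: Closing}

In this section we assume that the critical points of $f$ are simple. Let $E=K(C)$ and $\Gamma=\Gal(E/K)$, and let $\kappa<1$ be the absolute value of a uniformizer of $E$. The order of $\Gamma$ divides $(d-1)!$, so it is prime to $p$. A function between $\Gamma$-stable subsets of $E$ is \textbf{equivariant} if it commutes with $\Gamma$.

\begin{thm}
\label{Thm: Closing}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $Y\subset E\smallsetminus\TT$ be a nonempty finite $\Gamma$-stable set, and put $S=C\cup Y$. Let $h:f(S)\to E$ be an equivariant function such that
\begin{equation}
\label{Eq: Jump}
|h(x)-x|\leq\delta\quad\text{and}\quad|h(x)-x|<|x-x'|
\end{equation}
for all $x\in f(S)$ and $x'\in f(S)\smallsetminus\{x\}$. Put $F=h\circ f:S\to E$. Then there are a polynomial $g\in\Poly_d(K)$ and points $\hat s\in E$, for $s\in S$, such that:
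\begin{enumerate}
\item the coefficients of $g-f$ and the differences $\hat s-s$ have absolute value at most $\varepsilon$;
\item the roots of $g'$ are the points $\hat c$ with $c\in C$; and
\item $g(\hat s)=\widehat{F(s)}$ whenever $F(s)\in Y$.
\end{enumerate}
\end{thm}

It is essential that $\delta$ does not depend on $Y$. We will find the displacements $w(s)=\hat s-s$ as the fixed point of a contraction. The linear operator involved is an infinitesimal version of Thurston's pullback map \cite{DH}; compare the lifts of holomorphic motions in \cite{LSS}. We fix $Y$ and $S$ and begin with three lemmas.

\subsection{The Linear Estimate}

For a function $u:S\to E$ and an $E$-disk $B$, let $\osc_Bu$ be the maximum of $|u(s)-u(t)|$ over $s,t\in S\cap B$, or zero if $S\cap B$ is empty. Define
\[
\|u\|_B=\frac{\osc_Bu}{\diam B},\qquad[u]_B=\frac{\osc_Bu}{\diam f(B)},\qquad\|u\|=\sup_B\|u\|_B.
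\]
Each of these numbers is zero or an integer power of $\kappa$. The last is the Lipschitz constant of $u$, so it is a norm on functions modulo constants. A disk is \textbf{spanned} if it has the form $D(s,|s-t|)$ with distinct $s,t\in S$. For $E$-disks $B$ and $B_1$, put
\[
\theta(B,B_1)=\frac{\diam B}{\diam(B\cup B_1)}.
\]
This equals~$1$ if $B_1\subset B$, and it is at most $\kappa$ otherwise. Finally, define
\[
(\sigma u)(s)=\sum_{c\in C\smallsetminus\{s\}}\frac{u(s)-u(c)}{f''(c)(s-c)},\qquad s\in S.
\]
The operator $\sigma$ annihilates constants and preserves equivariance.

\begin{lem}
\label{Lem: Linear}
For every $E$-disk $B_1$, we have
\[
\|\sigma u\|_{B_1}\leq\max_{B\ \mathrm{spanned}}\theta(B,B_1)\,[u]_B.
\]
\end{lem}

\begin{proof}
By induction on $\#S$, the function $u$ is the sum of one of its values and of functions $\alpha\mathbf{1}_U$. Here $U\subset B$ is an open disk with the same radius as a spanned disk $B$, and $|\alpha|\leq\osc_Bu$. Fix such a pair $U\subset B$ and a point $z_0\in U$. Put $r=\diam B$ and $\rho=\diam f(B)$.

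Split the partial fraction expansion
\[
\frac1{f'(z)}=\sum_{c\in C}\frac1{f''(c)(z-c)}=\varphi_-(z)+\varphi_+(z),
\]
where $\varphi_-$ collects the terms with $c\in U$. Then $\sigma\mathbf{1}_U$ equals $\varphi_+$ on $S\cap U$ and $-\varphi_-$ on $S\smallsetminus U$. Let $\sum b_n(z-z_0)^n$ be the Laurent expansion of $1/f'$ on a thin annulus $r'<|z-z_0|<r$. Its terms with $n\geq0$ sum to $\varphi_+$ on $U$, and its terms with $n<0$ sum to $\varphi_-$ outside $U$. By \eqref{Eq: Diameter}, $|1/f'(z)|$ tends to $r/\rho$ as $|z-z_0|$ increases to $r$. Hence $|b_n|r^n\leq r/\rho$ for all $n$.

We claim that for $s,t\in S$,
\begin{equation}
\label{Eq: Pair}
|(\sigma\mathbf{1}_U)(s)-(\sigma\mathbf{1}_U)(t)|\leq\frac r\rho\cdot\frac{|s-t|}{\diam(B\cup\{s,t\})}.
\end{equation}
If both points lie in $U$, the left side is at most $|s-t|/\rho$. If exactly one does, the left side is at most $r/\rho$ and the last fraction equals~$1$. If neither does, the left side is at most
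\[
\frac{r^2\,|s-t|}{\rho\,|s-z_0|\,|t-z_0|}.
\]
Both distances in the denominator are at least $r$, and the larger is $\diam(B\cup\{s,t\})$. This proves \eqref{Eq: Pair}.

When $s,t\in B_1$, the last fraction in \eqref{Eq: Pair} is at most $\diam B_1/\diam(B\cup B_1)$. So $\|\sigma\mathbf{1}_U\|_{B_1}\leq\theta(B,B_1)/\rho$, and the lemma follows.
\end{proof}

\subsection{Moving the Critical Points}

For $w:S\to E$, define a polynomial $g_w$ and a function $\Psi(w):S\to E$ by
\[
g_w'(z)=da\prod_{c\in C}(z-c-w(c)),\qquad g_w(0)=f(0),\qquad\Psi(w)(s)=g_w(s+w(s))-f(s).
\]
If $w$ is equivariant, then $g_w\in K[z]$. The map $\Psi$ is polynomial in $w$ and vanishes at $w=0$. Write $\Psi=\Lambda+Q$, where $\Lambda$ is its linear part. All three maps preserve equivariance.

\begin{lem}
\label{Lem: Nonlinear}
The maps $\Psi$, $\Lambda$, and $Q$ are well defined on functions modulo constants, and $\Lambda\sigma u=u$ modulo constants. If $\|w\|,\|w'\|\leq\kappa$, then for every $E$-disk $B$,
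\[
[Q(w)]_B\leq\sup_{B'\supset B}\|w\|_{B'}^2\qquad\text{and}\qquad[Q(w)-Q(w')]_B\leq\kappa\|w-w'\|.
\]
\end{lem}

\begin{proof}
Let $s,t\in S\cap B$. Choose $\beta,\beta_c\in E$ with $|\beta|=\diam B$ and $|\beta_c|=\diam(B\cup\{c\})$, and put
\[
x=\frac{s-t}\beta,\quad X=\frac{w(s)-w(t)}\beta,\quad x_c=\frac{t-c}{\beta_c},\quad X_c=\frac{w(t)-w(c)}{\beta_c}.
\]
Then $g_w(s+w(s))-g_w(t+w(t))$ equals
\[
\Bigl(da\beta\prod_c\beta_c\Bigr)\,(x+X)\int_0^1\prod_c\Bigl(x_c+X_c+\tau\frac\beta{\beta_c}(x+X)\Bigr)\,d\tau,
\]
where the integral is the linear map $\tau^j\mapsto1/(j+1)$. The first factor has absolute value $\diam f(B)$. As $p>d$, the rest is a polynomial in $X$ and the $X_c$ with coefficients of absolute value at most~$1$. Only differences of values of $w$ occur, which gives the first assertion. The difference $Q(w)(s)-Q(w)(t)$ is the sum of the terms of degree at least~$2$. Each of $|X|$ and $|X_c|$ is at most $\|w\|_{B'}$ for some $E$-disk $B'\supset B$, and both estimates follow.

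For the remaining assertion, note that $(\Lambda w)(s)=f'(s)w(s)+P_w(s)$, where $P_w$ is a polynomial of degree at most $d-1$ with
\[
P_w'(z)=-\sum_cw(c)\frac{f'(z)}{z-c}.
\]
Let $w=\sigma u$, and let $P$ be the polynomial of degree at most $d-2$ that agrees with $u$ on $C$. Partial fractions give
\[
w(s)=\frac{u(s)-P(s)}{f'(s)}\quad(s\notin C),\qquad w(c)=-\frac{P'(c)}{f''(c)}\quad(c\in C).
\]
So $P_w'$ and $P'$ agree at the $d-1$ points of $C$, and $P_w-P$ is constant. Hence $\Lambda w-u$ is constant.
\end{proof}

We also need to tell the points outside $Y$ how to move. We let them follow their nearest neighbors in $Y$.

\begin{lem}
\label{Lem: Extension}
There is a linear operator sending each $w:S\to E$ to a function $\bar w:E\to E$ that agrees with $w$ on $Y$ and has the following properties. It preserves constants and equivariance, and $|\bar w|\leq\max|w|$. If a disk $B$ is disjoint from $Y$, then $\bar w$ is constant on $B\cap E$. For every $E$-disk $B$ and all $z,z'\in B\cap E$, we have $|\bar w(z)-\bar w(z')|\leq\osc_Bw$.
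\end{lem}

\begin{proof}
For each nonempty $Z\subset Y$, choose an orbit $O(Z)\subset Z$ of the stabilizer of $Z$ in $\Gamma$, in such a way that $O(\gamma Z)=\gamma O(Z)$ for $\gamma\in\Gamma$. Let $Z(z)$ be the set of points of $Y$ nearest to $z$, and let $\bar w(z)$ be the average of $w$ over $O(Z(z))$. The cardinality of this orbit is prime to $p$, so averaging does not increase absolute values. If $B$ misses $Y$, then $Z(z)$ is the same for all $z\in B$. If $B$ meets $Y$, then $Z(z)\subset B$ for all $z\in B$. The stated properties follow.
\end{proof}

\subsection{The Fixed Point}

\begin{proof}[Proof of Theorem~\ref{Thm: Closing}]
We seek an equivariant function $w$ such that
\begin{equation}
\label{Eq: Goal}
g_w(s+w(s))-F(s)-\bar w(F(s))\quad\text{is independent of }s\in S.
\end{equation}
By Lemma~\ref{Lem: Nonlinear}, it suffices to solve the following equation modulo constants:
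\begin{equation}
\label{Eq: Fixed}
w=\sigma\bigl(\bar w\circ F+(F-f)-Q(w)\bigr).
\end{equation}
Let $B$ be an $E$-disk. If $s,t\in S\cap B$ and $f(s)\neq f(t)$, then \eqref{Eq: Jump} shows that $F(s),F(t)\in f(B)$. Together with Lemma~\ref{Lem: Extension} and the discreteness of $|E^\times|$, this gives
\begin{equation}
\label{Eq: Terms}
\begin{gathered}
[F-f]_B\leq\min\Bigl\{\kappa,\frac\delta{\diam f(B)}\Bigr\},\qquad[\bar w\circ F]_B\leq\|w\|_{f(B)},\\
[\bar w\circ F]_B=0\quad\text{if }f(B)\cap Y=\emptyset.
\end{gathered}
\end{equation}

Define a \textbf{chain} to be a sequence of spanned disks $B^1,B^2,\ldots$ such that each $f(B^i)$ meets $Y$ and lies in the next disk of the sequence, if there is one. No disk occurs twice in a chain. Indeed, a repeated disk $B$ would satisfy $f^m(B)\subset B$, so that $f(B)\subset\Per$, whereas $Y$ misses $\Per$. Thus no chain is longer than the number $M$ of spanned disks.

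\smallskip
\textbf{Step 1: Existence.} We work in the finite-dimensional $K$-vector space of equivariant functions modulo constants. Put $Tw=\sigma(\bar w\circ F)$. Lemma~\ref{Lem: Linear} and \eqref{Eq: Terms} give
\[
\|Tw\|_{B_1}\leq\max\bigl\{\theta(B,B_1)\,\|w\|_{f(B)}:B\text{ spanned},\ f(B)\cap Y\neq\emptyset\bigr\}.
\]
In particular, $T$ has norm at most~$1$. Apply this inequality $M+1$ times. A term in which every factor $\theta$ equals~$1$ would produce a chain of length $M+1$. So $T^{M+1}$ has norm at most $\kappa$, and $1-T$ has an inverse of norm at most~$1$. By Lemmas~\ref{Lem: Linear} and~\ref{Lem: Nonlinear}, the map
\[
w\mapsto(1-T)^{-1}\sigma\bigl(F-f-Q(w)\bigr)
\]
is a contraction of the ball $\|w\|\leq\kappa$. Its fixed point solves \eqref{Eq: Fixed}. Let $w$ be the representative with $\sum_{c\in C}w(c)=0$.

\smallskip
\textbf{Step 2: Smallness.} We prove the following statement by induction on $n\geq1$. For each $r>0$ there is $\delta(n,r)>0$, independent of $Y$ and $h$, such that if $\delta\leq\delta(n,r)$, then $\|w\|_B\leq\kappa^n$ for all $E$-disks $B$ of diameter at least $r$.

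The case $n=1$ follows from Step~1. Assume the statement for $n$. Given $r$, take $r_1$ from Lemma~\ref{Lem: Trap}, and put
\[
r_2=\min\{\kappa^nr_1,\ |a|(\kappa^nr_1)^d\},\qquad\delta(n+1,r)=\min\{\delta(n,r_2),\ \kappa^{n+1}r_2\}.
\]
Let $\delta\leq\delta(n+1,r)$, and let $B_1$ be an $E$-disk with $\diam B_1\geq r_1$ and $\|w\|_{B_1}\geq\kappa^n$. By \eqref{Eq: Fixed} and Lemma~\ref{Lem: Linear}, there is a spanned disk $B$ with
\[
\theta(B,B_1)\cdot\max\bigl\{[\bar w\circ F]_B,\ [F-f]_B,\ [Q(w)]_B\bigr\}\geq\kappa^n.
\]
The maximum is at most~$1$, so $\diam B\geq\kappa^nr_1$. Hence both $B$ and $f(B)$ have diameter at least $r_2$. The inductive hypothesis, \eqref{Eq: Terms}, and Lemma~\ref{Lem: Nonlinear} now bound the three terms by $\kappa^n$, $\kappa^{n+1}$, and $\kappa^{2n}$, respectively. Therefore
\begin{equation}
\label{Eq: Propagate}
B\supset B_1,\qquad f(B)\cap Y\neq\emptyset,\qquad\|w\|_{f(B)}\geq\kappa^n.
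\end{equation}

Suppose that the statement fails for $n+1$. Then some $E$-disk $B_1$ of diameter at least $r$ has $\|w\|_{B_1}\geq\kappa^n$. This disk meets $S$, which is contained in $E\cap D(0,R)$. Take $B$ as in \eqref{Eq: Propagate}, put $B_2=f(B)$, and repeat with $B_2$ in place of $B_1$. For $i\geq2$, the disk $B_i$ contains $f^{i-1}(B_1)$ and meets $Y$. Its diameter is therefore at least $r_1$, by Lemma~\ref{Lem: Trap}, and the process never stops. The spanned disks so obtained form an infinite chain. This contradiction completes the induction.

\smallskip
\textbf{Step 3: Conclusion.} If $\delta\leq\delta(n,r)$, then $|w(s)-w(t)|\leq\max\{r,\kappa^nR\}$ for all $s,t\in S$. Since $|d-1|=1$, our normalization gives the same bound for $|w|$ and $|\bar w|$. Put $\hat s=s+w(s)$. The constant in \eqref{Eq: Goal} is fixed by $\Gamma$, so it lies in $K$. Subtracting it from $g_w$ gives $g\in\Poly_d(K)$ with
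\[
g(\hat s)=F(s)+\bar w(F(s)),\qquad s\in S.
\]
This proves the second and third assertions. As $\delta\to0$, we have $w\to0$ and $F-f\to0$ uniformly in $Y$ and $h$. So $g'\to f'$, and evaluating the last equation at one critical point shows that $g\to f$.
\end{proof}

\section{Interior Points}
\label{Sec: Interior}

We return to an arbitrary $f\in\Poly_d(K)$ with $p>d$. Call a $K$-disk $B$ \textbf{full} if no point of $B\cap K$ has an orbit meeting $\TT\cup C$. Theorem~B says that there is no full disk when $q$ is large.

A full disk lies in $D(0,R)$, because it is the smallest disk containing its $K$-points. It contains an escaping point of $k$, by Lemma~\ref{Lem: Trap}. If it contains no critical point, then its image is again full, by Lemma~\ref{Lem: Disks}. We will follow the orbit of a well-chosen full disk and bound the number of its encounters with critical points. The bound comes from a variant of Dickson's lemma.

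\begin{lem}
\label{Lem: Sequences}
There is an integer $M(d)$ bounding the length of every sequence of triples of integers $(c_i,h_i,j_i)$, $i=1,2,\ldots$, such that:
\begin{enumerate}
\item $1\leq c_i\leq d-1$ and $0\leq h_i,j_i\leq(d-1)!\,d^{i-1}$; and
\item if $i<i'$, $c_i=c_{i'}$, and $h_i\leq h_t$ for all $i\leq t\leq i'$, then $j_{i'}<j_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The finite sequences with these properties form a finitely branching tree. By K\"onig's lemma, it suffices to exclude an infinite sequence. Such a sequence would have infinitely many indices $i$ with $h_i=\min_{t\geq i}h_t$. Infinitely many of them would share the same $c_i$. Along those indices the nonnegative integers $j_i$ would decrease strictly, which is impossible.
\end{proof}

We set $N(d)=d^{M(d)}$.

\begin{proof}[Proof of Theorem~B]
Suppose that a full disk exists. We will show that $q<N(d)$.

For a $K$-disk $B$, let $B^+\supset B$ be the disk of diameter $\diam B/|\pi|$. There are only finitely many full disks with diameter above a given positive bound, and $G(B^+)\to0$ as $\diam B\to0$. So we may choose a full disk $B_0$ for which $G_0=G(B_0^+)$ is maximal. Put $B_n=f^n(B_0)$. As $0<G(B_0)<G_0$, there is a least $m\geq1$ with $G(B_m)>G_0$. Let $D$ be the degree of $f^m$ on $B_0$.

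\smallskip
\textbf{Step 1: $q<D$.} By Lemma~\ref{Lem: Disks} and the chain rule, $(f^m)'$ has $D-1$ roots in $B_0$. There are $q$ open disks of radius $\diam B_0$ inside $B_0$ that meet $K$. Suppose that one of them, $U$, contains no root of $(f^m)'$. Then $f^m$ maps $U$ onto an open disk of radius $\diam B_m$, multiplies distances by a constant, and maps the $K$-points onto the $K$-points. The $K$-disk $b\subset U$ with $b^+=B_0$ is full. Hence $f^m(b)$ is full, and $f^m(b)^+=B_m$. This contradicts the maximality of $G_0$. So $q\leq D-1$.

\smallskip
\textbf{Step 2: Encoding the encounters.} Let $E=K(C)$, and let $\kappa$ be the absolute value of a uniformizer of $E$. For disks $B\subset B'$, write
\[
\ell(B,B')=\log_{1/\kappa}\frac{\diam B'}{\diam B}.
\]
For $0\leq n<m$, let $A_n\supset B_n$ be the disk with $G(A_n)=G_0$. Two of these disks that meet are equal. Moreover, $A_0=B_0^+$ and $A_{n+1}\subset f(A_n)$.

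Let $n_1<\cdots<n_\nu$ be the times $n<m$ at which $A_n$ contains a critical point. At all other times $f$ has degree~$1$ on $B_n$, so $D\leq d^\nu$. By \eqref{Eq: Ratio}, the quantity $\ell(B_n,A_n)$ grows by a factor of at most $d$ at each time $n_i$, and it does not grow at any other time. Its initial value is the ramification index of $E/K$. Hence
\[
\ell(B_{n_i},A_{n_i})\leq(d-1)!\,d^{i-1}.
\]
Let $J_i\subset A_{n_i}$ be the smallest disk that contains $B_{n_i}$ and meets $C$. It is an $E$-disk. Choose $c_i\in J_i\cap C$, and put
\[
h_i=\ell(B_{n_i},J_i),\qquad j_i=\lfloor\ell(J_i,A_{n_i})\rfloor.
\]
After numbering the critical points, the triples $(c_i,h_i,j_i)$ satisfy the first condition of Lemma~\ref{Lem: Sequences}.

\smallskip
\textbf{Step 3: The second condition.} Suppose that $i<i'$, that $c_i=c_{i'}$, and that $h_i\leq h_t$ for $i\leq t\leq i'$. Let $W_{n_{i'}}\supset B_{n_{i'}}$ be the disk with $\ell(B_{n_{i'}},W_{n_{i'}})=h_i$. It is contained in $J_{i'}$. Working backward, for $n_i\leq n<n_{i'}$ let $W_n\supset B_n$ be the disk with $f(W_n)=W_{n+1}$. Then $G(W_n)\leq G_0$, so $W_n\subset A_n$. By \eqref{Eq: Ratio}, we also have $\ell(B_n,W_n)\leq h_i$.

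We claim that $\ell(B_n,W_n)=\ell(B_{n+1},W_{n+1})$ for $n_i\leq n<n_{i'}$. This is clear if $W_n=B_n$. Otherwise, every critical point is at distance at least $\diam W_n$ from a center of $B_n$. At a time $n=n_t$ this follows from $0<\ell(B_n,W_n)\leq h_t$, and at any other time it follows from $W_n\subset A_n$. The equality case of \eqref{Eq: Ratio} proves the claim.

It follows that $W_{n_i}=J_i$, and so
\[
G(J_{i'})\geq G(W_{n_{i'}})=d^{\,n_{i'}-n_i}G(J_i)>G(J_i).
\]
Both $J_i$ and $J_{i'}$ are $E$-disks containing $c_i$. Thus $J_i\subset J_{i'}$ and $\ell(J_i,J_{i'})\geq1$. Since $A_{n_i}=A_{n_{i'}}$, we obtain $j_{i'}<j_i$.

Lemma~\ref{Lem: Sequences} now gives $\nu\leq M(d)$, so that $q<D\leq N(d)$.
\end{proof}

In small degrees, a count of critical points replaces the hypothesis on $q$.

\begin{prop}
\label{Prop: Small}
Suppose that $d\leq4$, that $p>d$, and that $f$ has a critical point in $K\cap\KK$. Then there is no full disk.
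\end{prop}

\begin{proof}
Suppose that there is one. Its images remain full until one of them contains a critical point. They cannot all be full, since they are unbounded. So some full disk $B$ contains a critical point. That point is not in $K$, and it is separable over $K$ because $p>d$. Hence $B$ also contains a distinct conjugate of it.

Let $D_0$ be the smallest disk containing $\KK$. It contains $B$, and therefore an escaping point. The set $f^{-1}(D_0)$ contains $\KK$, and it is a disjoint union of disks $D_1,\ldots,D_m$ on which the degrees of $f$ sum to $d$. If $m=1$, then $D_1\supset D_0$ and $f(D_0)\subset D_0$, which is impossible. So $m\geq2$. By Lemma~\ref{Lem: Disks}, the disks $D_1,\ldots,D_m$ together contain $d-m\leq2$ critical points.

The set $B\cap K$ cannot be covered by fewer than $q$ disks of diameter less than $\diam B$. As $q>d\geq m$, the disk $B$ lies in one of $D_1,\ldots,D_m$. These disks then contain two critical points outside $K$ and one in $K$, a contradiction.
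\end{proof}

\section{Density of Hyperbolic Polynomials}
\label{Sec: Density}

We now combine the two preceding sections. To meet the condition \eqref{Eq: Jump}, we shorten an orbit segment until it makes no intermediate visit to the site of the perturbation. This device is familiar from Pugh's closing lemma \cite{Pugh}.

\begin{proof}[Proof of Theorem~A]
The polynomials whose critical points are all trapped are hyperbolic, and they form an open set. We show that this set meets every nonempty open set $\mathcal W\subset\Poly_d(K)$.

Having simple critical points with distinct critical values is a Zariski open condition, and $z^d-dz$ satisfies it. After shrinking $\mathcal W$, we may assume that it holds throughout $\mathcal W$. Then $K(c)=K(f(c))$ for each critical point $c$ of each $f\in\mathcal W$.

Choose $f\in\mathcal W$ with the fewest untrapped critical points, and suppose that it has at least one. Among the fields $K(c)$ with $c$ an untrapped critical point, let $L$ be one of minimal degree. Let $V$ be the set of untrapped critical values lying in $L$. Then $K(v)=L$ for every $v\in V$. Take $E$ and $\Gamma$ as in Section~\ref{Sec: Closing}, and note that $\Gamma$ preserves $\TT\cap E$.

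Fix $\varepsilon>0$ so small that the following hold for every $g\in\Poly_d(K)$ with coefficients within $\varepsilon$ of those of $f$:
\begin{itemize}
\item $g\in\mathcal W$, and every point of $\TT$ is trapped for $g$;
\item every point within $\varepsilon$ of a trapped critical point of $f$ is trapped for $g$; and
\item $g(z')\in\TT$ whenever $|z|\leq R$, $f(z)\in\TT$, and $|z'-z|\leq\varepsilon$.
\end{itemize}
Take $\delta$ from Theorem~\ref{Thm: Closing}. Decrease it so that it is less than the distance between any two critical values, the distance from $V$ to $\TT$, and the distance from $L$ to any critical value outside $L$. We say that a point is \textbf{near} a set if it is within $\delta$ of some point of that set.

We construct a nonempty $\Gamma$-stable set $I$ of untrapped critical values. For each $\Gamma$-orbit in $I$ we also construct one representative $v\in V$ and one orbit segment $y_0,\ldots,y_n$ of $f$ in $L$, with $n\geq1$. These will satisfy
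\begin{equation}
\label{Eq: Segment}
|y_0-v|\leq\delta,\qquad y_0,\ldots,y_{n-1}\notin\TT,\qquad y_1,\ldots,y_{n-1}\text{ are not near }I.
\end{equation}

\textbf{Case 1: Some point of $L$ near $V$ is trapped.} Follow its orbit until the first entry into $\TT$, and discard the part before the last visit near $V$. The remaining segment starts near some $v\in V$ and ends with $y_n\in\TT$. Put $I=\Gamma v$.

\smallskip
\textbf{Case 2: No point of $L$ near $V$ is trapped.} Apply Theorem~B over $L$ if $q\geq N(d)$, and Proposition~\ref{Prop: Small} over $L$ otherwise. For every $v\in V$ we obtain an orbit segment $y_0,\ldots,y_n$ in $L$ such that $y_0$ is near $v$ and $y_{n-1}$ is a critical point. None of its points is trapped, so $y_n\in V$.

Partition $V$ into classes of conjugate points, and view each segment as an arrow from the class of $v$ to the class of $y_n$. Every class has an outgoing arrow, so there is a cycle $Z$ of classes. In each segment of this cycle, consider the last index $i\leq n-1$ for which $y_i$ is near a class of $Z$, and discard the points before $y_i$. Each class of $Z$ still has exactly one incoming arrow, and that arrow starts in $Z$. So the shortened arrows again contain a cycle. Keep the segments of this second cycle, and let $I$ consist of all conjugates of the points in its classes.

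\smallskip
In both cases \eqref{Eq: Segment} holds. Let $Y$ consist of the conjugates of the points $y_0,\ldots,y_{n-1}$ of the chosen segments, and put $S=C\cup Y$. Define $h(\gamma v)=\gamma y_0$ for each segment and each $\gamma\in\Gamma$. This is well defined because $y_0\in L=K(v)$. Let $h$ be the identity on $f(S)\smallsetminus I$. A point of $f(S)$ is a critical value, or lies in $\TT$, or is conjugate to some $y_i$ with $0<i<n$. By the choice of $\delta$ and \eqref{Eq: Segment}, each point of $I$ is therefore at distance more than $\delta$ from the other points of $f(S)$. So \eqref{Eq: Jump} holds.

Let $g\in\mathcal W$ be the polynomial supplied by Theorem~\ref{Thm: Closing}. If $c\in C$ and $f(c)=\gamma v\in I$, then
\[
g^n(\hat c)=\widehat{\gamma y_{n-1}}.
\]
In Case~1 this implies $g^{n+1}(\hat c)\in\TT$, so $\hat c$ is trapped for $g$. In Case~2 the right side is another critical point $\hat c'$ with $f(c')\in I$. The orbit of $\hat c$ then lands on a cycle containing a critical point. Such a cycle is attracting, so $\hat c$ is again trapped for $g$.

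If $c$ was already trapped for $f$, then $\hat c$ is trapped for $g$ by the choice of $\varepsilon$. Thus $g$ has fewer untrapped critical points than $f$, a contradiction.
\end{proof}

\section{Persistent Critical Points}
\label{Sec: Persistent}

In this section $p$ is arbitrary and $K$ has characteristic different from~$2$. Say that $f\in K(z)$ \textbf{expands} a nonempty compact open set $\Omega\subset\OO_K$ if $f(\Omega)\subset\Omega$ and $|(f^n)'|>1$ on $\Omega$ for some $n\geq1$.

In that case $\Omega$ lies in the Julia set. Indeed, if the iterates were equicontinuous near $z\in\Omega$, they would all map some disk about $z$ into $D(0,1)$, and their derivatives at $z$ would be bounded. By compactness, any $g\in K(z)$ for which $g-f$ and $g'-f'$ are small enough on $\Omega$ also expands $\Omega$.

\begin{prop}
\label{Prop: Persistent}
Suppose that $f_0\in K(z)$ fixes $\infty$ and expands $\Omega$, and let $d\geq\deg(f_0)+2$. Then there is a polynomial $H\in K[z]$ such that $f=f_0+H$ has degree $d$, and every map in a neighborhood of $f$ in $\Rat_d(K)$ has a $K$-rational critical point in its Julia set.
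\end{prop}

\begin{proof}
Let $m$ be the order of the pole of $f_0$ at $\infty$, and fix $b\in\Omega$. For $c\in K$ of large absolute value, consider
\[
H(z)=\alpha z^{m+1}+\beta z^{m+2}+\eta\,(z-c)^2z^{m+d-\deg(f_0)-2}.
\]
The conditions $f(c)=b$ and $f'(c)=0$ do not involve $\eta$. With $X=\alpha c^{m+1}$ and $X'=\beta c^{m+2}$, they read
\[
X+X'=b-f_0(c),\qquad(m+1)X+(m+2)X'=-cf_0'(c).
\]
This system has determinant~$1$, and its right sides are $O(|c|^m)$. So $\alpha,\beta\to0$ as $|c|\to\infty$. Choose $c$ large, and then choose $\eta$ small, so that $f$ expands $\Omega$. By avoiding two values of $\eta$, we also arrange that $\deg(f)=d$ and $f''(c)\neq0$.

Any $g\in\Rat_d(K)$ close to $f$ expands $\Omega$. By Hensel's lemma it has a critical point $c_g\in K$ close to $c$. Then $g(c_g)$ is a point of $K$ close to $b$, so it lies in $\Omega$. Hence $c_g$ is in the Julia set of $g$.
\end{proof}

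\begin{proof}[Proof of Theorem~C]
The polynomial $(z^q-z)/\pi$, familiar from \cite{WS} when $K=\QQ_p$, expands $\OO_K$. Proposition~\ref{Prop: Persistent} then gives the first assertion, and also the second when $q=2$. For $q\geq3$, it remains to find a rational function of degree~$3$ that fixes $\infty$ and expands $\OO_K^\times$.

We first choose a function $\chi\in\FF_q(x)$ of degree~$2$ that is unramified at every point of $\FF_q$ and omits at least two points of $\PP^1(\FF_q)$ on $\PP^1(\FF_q)$. For odd $q$, take $\chi(x)=x+\nu/x$ with $\nu$ a nonsquare; it omits $(q+1)/2$ points. For even $q$, take $\chi(x)=x^2+x$; it omits $q/2$ points.

Let $\omega\in\OO_K$ lift a generator $\tilde\omega$ of $\FF_q^\times$. Postcompose $\chi$ with the M\"obius transformation that sends two omitted points to $0$ and $\infty$ and sends $\chi(\infty)$ to $\tilde\omega$. The result has the form $\tilde\omega+\tilde\varphi$. Here $\tilde\varphi$ is a polynomial of degree at most~$1$ divided by a monic quadratic with no root in $\FF_q$. Neither $\tilde\omega+\tilde\varphi$ nor $\tilde\varphi'$ vanishes at a point of $\FF_q$. Lift the coefficients to $\OO_K$ to obtain $\varphi\in K(x)$ of the same form, and put
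\[
f_0(z)=\omega z+\varphi\left(\frac{z-1}\pi\right).
\]
This map has degree~$3$ and fixes $\infty$.

Let $z\in\OO_K^\times$ and $x=(z-1)/\pi$. If $z\not\equiv1\pmod\pi$, then $|\varphi(x)|\leq|\pi|$ and $|\varphi'(x)|\leq|\pi|^2$. So $f_0(z)\equiv\omega z\pmod\pi$ and $|f_0'(z)|=1$. If $z\equiv1\pmod\pi$, then $x\in\OO_K$. So $f_0(z)$ is a unit and $|f_0'(z)|=|\pi|^{-1}$. Since $\tilde\omega$ generates $\FF_q^\times$, the second case occurs among any $q-1$ consecutive points of an orbit. Hence $f_0$ expands $\OO_K^\times$.
\end{proof}

\end{document}
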